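\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ve}{\varepsilon}

\title{\bf On the Rate of Collapse at Infinity of a Complete Manifold
with Nonnegative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $M^n$ be a complete noncompact manifold with nonnegative Ricci
curvature. Volume comparison and the linear volume growth theorem of Calabi
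and Yau show that a unit ball at a large distance $r$ from a fixed point
has volume at least $c\,r^{-(n-1)}$. In 1981 and 1982, Cheng, Li and Yau
[CLY] and Cheeger, Gromov and Taylor [CGT] related volume to the
injectivity radius. If the sectional curvature is bounded, the estimate of
[CGT] bounds the injectivity radius below by $c\,r^{-(n-1)}$ as well. Some
decay does occur. In 1988, Croke and Karcher constructed metrics of positive
Ricci curvature on $\R^4$, and in higher dimensions, for which the volumes
of unit balls tend to zero uniformly at infinity [CrKa]. In the warped
products that go back to Nabonnand [Nab], a noncontractible circle shrinks
at infinity.

This leaves the problem of finding the fastest rate at which $M^n$ can
collapse uniformly at infinity. We know of no general bound better than the
exponent $n-1$. Sharper information is available in the presence of
symmetry. Pan and Wei gave examples with a circle of length about $r^{-q}$
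for every $q>0$, in a dimension depending on $q$ [PaWe]. Navarro, Pan and
Zhu bounded the Hausdorff dimension of orbits in an $\mathrm{RCD}(0,N)$
space with a nilpotent group action whose quotient is a ray [NPZ]. For a
one dimensional group, their bound corresponds to $n\ge 1+(2q+1)^2$.

Here we find the optimal exponents in every dimension $n\ge5$, with no
assumption on symmetry, diameter growth or volume growth. The volumes of
unit balls can decay uniformly like $r^{-\alpha}$ if and only if
\[
\alpha\le\max_{k\in\{0,\dots,n-1\}}\frac{\sqrt{k(n-1)}-k}{2},
\]
a number which is at most $(n-1)/8$ [Corollary~\ref{uniform}]. Under an
upper bound on sectional curvature, the injectivity radius can decay
uniformly like $r^{-\beta}$ if and only if $\beta\le(\sqrt{n-1}-1)/2$.
Without that bound, the same exponent governs the lengths of loops of
infinite order [Theorem~\ref{loops}]. In fact the corresponding lower bounds
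hold on all but a vanishing proportion of a large ball, and we find the
optimal volume exponent for every radius $r^{-a}$ with $a\ge0$
[Theorem~\ref{volume}]. We make no claim about the exceptional points, or
about optimality when $n\le4$.

The proof uses the entropy of the heat kernel, studied in this setting by
Ni [Ni], and the gradient estimate of Bakry and Ledoux [BaLe]. The Fisher
metric of the heat kernel, and its relation to entropy, are used in work of
Ge [Ge] and Koirala [Koi]; see also Bamler [Bam]. The device of placing the
pole of a second heat kernel along a long heat evolution, and controlling
the two kernels by a gradient estimate, appears in [Int, Section 5].
Colding and Naber [CoNa] and Kapovitch and Wilking [KaWi] compared small
balls by means of flows. Our Lemma~\ref{integer} is in the spirit of the
rescaling theorem of [KaWi], although we do not use their results.

Section 1 contains the precise statements and the examples. In Section 2 we
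compare heat kernels at different scales. In Section 3 we pass to
logarithmic coordinates, where the entropy satisfies a first order
differential inequality, and we prove the Volume Theorem,
Theorem~\ref{volume}. Section 4 gives its consequences and verifies the
examples.

\section{Statements}

From now on $M^n$ is connected, complete and noncompact, without boundary,
with $n\ge3$ and $\Ric\ge0$. Fix $p\in M$, and let $V(x,\rho)$ be the
volume of the ball $B(x,\rho)$.

\begin{definition}
A property of $x$ and $r$ holds {\em at most points of $B(p,r)$} if the set
of $x\in B(p,r)$ where it fails has volume $o(V(p,r))$ as $r\to\infty$.
\end{definition}

\begin{definition}
For integers $k\ge0$ and real $a\ge0$ let
\[
\varphi(k)=\frac{\sqrt{k(n-1)}-k}{2},\qquad
D(a)=\max_{0\le k\le n-1}\big(\varphi(k)-ak\big).
\]
We write $\alpha_n=D(0)$ and $\beta_n=\varphi(1)=(\sqrt{n-1}-1)/2$.
\end{definition}

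Since $\varphi(k)/k$ decreases for $k\ge1$, we have $D(\beta_n)=0$. Also
$\alpha_n\le(n-1)/8$, with equality when $4$ divides $n-1$. For instance
$\alpha_5=1/2$, $\alpha_7=\sqrt3-1$ and $\alpha_9=1$.

\begin{example}\label{model}
Let $1\le k\le n-2$, $l=n-1-k$ and $q=\varphi(k)/k$. Let $M_k$ be
$\R^{l+1}\times T^k$ with the metric
\[
dr^2+r^2(1+r^2)^{-1/2}\,g_{S^l}+(1+r^2)^{-q}\,g_{T^k},
\]
where $S^l$ is the unit sphere and $T^k$ is a flat torus. At infinity the
sphere grows like $r^{1/2}$, while the torus has diameter about $r^{-q}$ and
volume about $r^{-\varphi(k)}$. These are the warping functions of [PaWe].
\end{example}

Our main result says that no manifold collapses faster than these.

\begin{theorem}[Volume Theorem]\label{volume}
For every $a\ge0$ and $\ve>0$,
\[
V(x,r^{-a})\ \ge\ r^{-na-D(a)-\ve}
\]
at most points of $B(p,r)$.
\end{theorem}

In particular, most points satisfy $V(x,1)\ge r^{-\alpha_n-\ve}$. At the
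scale $r^{-\beta_n}$, most balls have Euclidean volume up to a factor
$r^{-\ve}$.

\begin{corollary}\label{uniform}
If $V(x,1)\le A\,d(p,x)^{-\alpha}$ for some $A$ and all $x\neq p$, then
$\alpha\le\alpha_n$.
\end{corollary}

\begin{theorem}[Short Loop Theorem]\label{loops}
Let $\ve>0$. At most points $x$ of $B(p,r)$, every loop which represents an
element of infinite order in $\pi_1(M,x)$ has length at least
$r^{-\beta_n-\ve}$. If the sectional curvature of $M$ is bounded above,
then also $\inj(x)\ge r^{-\beta_n-\ve}$ at most points of $B(p,r)$.
\end{theorem}

\begin{proposition}\label{sharp}
Let $n\ge5$. Suppose that $k=1$, or that $k\ge2$ attains the maximum
defining $D(a)$ for some $a\ge0$. Then $M_k$ has positive Ricci curvature
and bounded sectional curvature, and there is a constant $A$ with
\[
V(x,\rho)\le A\rho^{n-k}d(p,x)^{-\varphi(k)}
\qquad(\rho\le1\le d(p,x)).
\]
On $M_1$, each such $x$ lies on a loop of infinite order and length at most
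$A\,d(p,x)^{-\beta_n}$. Hence the exponents in Theorem~\ref{volume},
Corollary~\ref{uniform} and Theorem~\ref{loops} are optimal for all
$n\ge5$.
\end{proposition}

\section{Heat Kernels at Different Scales}

The letter $C$ denotes constants depending only on $n$. Let $P_t=e^{t\Delta}$
have kernel $h_t(x,y)$, and put $\ell_t=-\log h_t$. With $d=d(x,y)$ and
derivatives taken in either variable, we have
\begin{gather}
C^{-1}e^{-d^2/3t}\le V(x,\sqrt t)\,h_t(x,y)\le Ce^{-d^2/5t},
\qquad \Delta\ell_t\le \frac n{2t},\label{LY}\\
|\nabla\ell_t|^2+|\Delta\ell_t|+|\partial_t\ell_t|
\le \frac Ct\Big(1+\frac{d^2}t\Big).\label{der}
\end{gather}
The first line is due to Li and Yau [LiYau]. The second follows from it and
from Hamilton's estimates, in the forms given in [Kot] and [Wu]. We also use
the two gradient estimates
\begin{gather}
|\nabla P_tF|^2\le P_t|\nabla F|^2-\frac{2t}n(P_t\Delta F)^2,\label{BL}\\
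2t\,|\nabla P_tF|^2\le P_tF^2-(P_tF)^2,\label{RP}
\end{gather}
see [BaLe] and [BGL]. By (\ref{LY}), (\ref{der}) and a cutoff argument, they
apply to functions which grow polynomially together with the derivatives
that occur. The same bounds justify the integrations by parts below.
Finally, since $M$ is noncompact, the Calabi--Yau estimate [SchYau] and
volume comparison give
\begin{equation}\label{CY}
C^{-1}\frac R\rho\le\frac{V(x,R)}{V(x,\rho)}\le\Big(\frac R\rho\Big)^n
\qquad(R\ge\rho).
\end{equation}

The entropy and the effective dimension at $x$ are
\[
S(x,\tau)=\int\ell_\tau h_\tau\,dy,\qquad
m(x,\tau)=2\tau\,\partial_\tau S
=2\tau\!\int|\nabla_y\ell_\tau|^2h_\tau\,dy
=2\tau\!\int(\Delta_y\ell_\tau)h_\tau\,dy.
\]
By (\ref{LY}) and (\ref{CY}), we have $0\le m\le n$ and
\begin{equation}\label{SV}
|S(x,\tau)-\log V(x,\sqrt\tau)|\le C,\qquad
|S(x,\tau)-S(y,\tau)|\le C\log\Big(2+\frac d{\sqrt\tau}\Big).
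\end{equation}
Put $H_t=h_t(p,\cdot)$, $f_t=-\log H_t$, and
\[
I(t)=\partial_tS(p,t),\qquad
\sigma(t,\tau)=\int S(x,\tau)H_t(x)\,dx,\qquad
\bar m(t,\tau)=2\tau\,\partial_\tau\sigma(t,\tau).
\]
The symbol $\partial_t\sigma$ always means the derivative in the first
variable.

Given $t$ and $\tau$, let $\E_x$ be integration in $y$ against
$h_\tau(x,y)$, and let $\E=\int\E_x(\cdot)H_t(x)\,dx$. For a function
$g(x,y)$ put
\[
\bar\nabla g(x)=\int g(x,y)\nabla_xh_\tau(x,y)\,dy,\qquad
\CC(g)=\E\big[\langle\nabla f_{t+\tau}(y),\nabla_yg\rangle
-\langle\nabla f_t(x),\bar\nabla g(x)\rangle\big].
\]
Thus $\CC$ is linear. Integration by parts gives
$\E_x\langle\nabla_y\ell_\tau,\nabla_yg\rangle=\E_x\Delta_yg$, and
$\bar\nabla\ell_\tau=\nabla S$. Therefore
\begin{equation}\label{Cl}
\CC(\ell_\tau)=I(t+\tau)-\partial_t\sigma(t,\tau).
\end{equation}

\begin{lemma}\label{two}
For $t,\tau>0$ and $g$ as above, of polynomial growth together with its
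derivatives,
\[
I(t)-I(t+\tau)+2\,\CC(g)+\E|\nabla_yg|^2
\ \ge\ \frac{2\tau}n\big(I(t+\tau)+\E\Delta_yg\big)^2 .
\]
\end{lemma}

\begin{proof}
Fix $x$ and apply (\ref{BL}) at $x$ to $F=f_{t+\tau}+g(x,\cdot)$. Use
\[
|\nabla P_\tau F|^2\ge2\langle\nabla P_\tau F,\nabla f_t\rangle-|\nabla f_t|^2,
\]
integrate against $H_t(x)$, and apply Jensen's inequality to the last term
of (\ref{BL}). It remains to note that $\int|\nabla f_t|^2H_t=I(t)$ and
\[
\E|\nabla f_{t+\tau}(y)|^2=\E\,\Delta f_{t+\tau}(y)
=\int\langle\nabla P_\tau f_{t+\tau},\nabla f_t\rangle H_t=I(t+\tau).
\qedhere
\]
\end{proof}

Taking $g=0$ shows that $I$ is nonincreasing. As $p$ is arbitrary, so is
$\tau\mapsto m(x,\tau)/\tau$. The next lemma lets us pass from the average
$\sigma$ to most points.

\begin{lemma}\label{conc}
If $t\ge4\tau$, then $|\partial_t\sigma(t,\tau)|\le C/t$ and
\[
\int\big(S(x,\tau)-\sigma(t,\tau)\big)^2H_t(x)\,dx\le C\log(t/\tau).
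\]
\end{lemma}

\begin{proof}
Write $S=S(\cdot,\tau)$. Take $g=\lambda\ell_\tau$ in Lemma~\ref{two},
discard the right side, and optimize $\lambda$. By (\ref{Cl}),
\[
\big(\partial_t\sigma-I(t+\tau)\big)^2\le\frac n{2\tau}\big(I(t)-I(t+\tau)\big).
\]
The integral of the right side over $[u,3u]$ is at most
$nI(u)/2\le n^2/4u$. By Cauchy--Schwarz, $\int_u^{3u}|\partial_t\sigma|\,dt\le C$.
This holds for every pole $p$, so $\|P_uS-P_{3u}S\|_\infty\le C$. Applying
$P_u$ and (\ref{RP}), we get
$\|\nabla P_{2u}S-\nabla P_{4u}S\|_\infty\le C/\sqrt u$. By (\ref{RP}) and
(\ref{SV}), $\nabla P_uS\to0$ as $u\to\infty$. Summing over dyadic values of
$u$ gives
\[
\|\nabla P_uS\|_\infty\le C/\sqrt u .
\]
The bound on $\partial_t\sigma$ now follows from (\ref{der}) and
\[
\partial_t\sigma=\int\big(P_{t/2}S-P_{t/2}S(p)\big)\,\Delta H_{t/2}.
\]
The variance in the statement equals
\[
P_{t-2\tau}\big(P_{2\tau}S^2-(P_{2\tau}S)^2\big)(p)
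+2\int_{2\tau}^tP_{t-u}|\nabla P_uS|^2(p)\,du .
\]
The first term is at most $C$ by (\ref{SV}), and the second is at most
$C\log(t/\tau)$.
\end{proof}

We need a second test function, which detects only the directions that are
visible at a larger scale $\sqrt s$. Define
\[
\Phi:M\to L^2(M),\qquad \Phi(x)=\sqrt{8s\,h_s(x,\cdot)} .
\]
Calculations with $\Phi$ are made for each value of the second variable and
then integrated. The Fisher metric is $G=G_s=d\Phi^*d\Phi$, so that
$G(v,v)=2s\int(\partial_v\ell_s)^2h_s$. Applying (\ref{RP}) to
$\partial_v\ell_s$ shows that the eigenvalues of $G$ lie in $[0,1]$. Thus
$\Phi$ is $1$-Lipschitz. Also $\|\Phi\|^2=8s$, and
$\|\Delta\Phi\|\le C/\sqrt s$ by (\ref{der}).

Put $e=e_s=\tr G$ and $\bar e(t,s)=\int e_sH_t$. Differentiating the
definition of $S$ gives $e_s=2s(\partial_sS-\Delta S)$. By Lemma~\ref{conc},
\begin{equation}\label{ebar}
|\bar e(t,s)-\bar m(t,s)|=2s\,|\partial_t\sigma(t,s)|\le Cs/t\qquad(t\ge4s).
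\end{equation}
The test function is
\[
W(x,y)=\tfrac12\|\Phi(y)-\Phi(x)\|^2=8s-\langle\Phi(x),\Phi(y)\rangle .
\]

\begin{lemma}\label{fisher}
Let $0<\tau\le s\le t$. Then
\begin{equation}\label{Wa}
\int\Big(\big|\E_x\Delta_yW-e(x)\big|
+\Big|\frac{\E_x|\nabla_yW|^2}{2\tau}-\tr G^2(x)\Big|\Big)H_t(x)\,dx
\le C\sqrt{\tau/s}.
\end{equation}
Moreover there is a function $c(t,s)$, independent of $\tau$, such that
$|c|\le C/\sqrt{st}$ and
\begin{equation}\label{Wb}
|\CC(W)-\tau c(t,s)|\le C\tau\frac{\sqrt\tau}{s\sqrt t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=d(p,\cdot)/\sqrt t$ and $\omega=e^{-\xi}/V(p,\sqrt t)$. Each
$(1+\xi)^j\omega$ has integral at most $C(n,j)$. For $t\le t'\le2t$, both
$H_{t'}$ and $t|\partial_tH_{t'}|$ are at most $C\omega$. We will prove
(\ref{Wa}) with $\omega$ in place of $H_t$.

{\em Step 1: two weighted estimates.} Let $\omega'$ be $\omega$ or
$(1+\xi^2)\omega$, so that $|\nabla\omega'|\le C\omega'/\sqrt t$. Bochner's
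formula and integration by parts give
\[
\int|\nabla^2F|^2\omega'\le C\int\big((\Delta F)^2+|\nabla F|^2/t\big)\omega'.
\]
Consequently
\begin{equation}\label{hess}
\int|\nabla^2f_t|^2\omega\le C/t^2,\qquad
\int|\nabla^2\Phi|^2(1+\xi^2)\,\omega\le C/s .
\end{equation}
Next, for $F$ with values in a Hilbert space and $0<v\le t$,
\begin{equation}\label{incr}
\iint|F(y)-F(x)|^2h_v(x,y)\,\omega(x)\,dx\,dy
\le Cv\int\big(|\nabla F|^2+|F|^2/t\big)\omega .
\end{equation}
Indeed, the spectral theorem gives
$\iint|A(y)-A(x)|^2h_v\le2v\int|\nabla A|^2$. Apply this to
$A=\sqrt\omega\,F$, and use (\ref{LY}) together with
\[
|\sqrt\omega(x)-\sqrt\omega(y)|\le\sqrt\omega(y)\,\frac d{\sqrt t}\,e^{d/\sqrt t}.
\]

{\em Step 2: proof of (\ref{Wa}).} Write $\delta\Phi=\Phi(y)-\Phi(x)$, so
that $\|\delta\Phi\|\le d$. Let $B=d\Phi\,d\Phi^*$, regarded as a
Hilbert--Schmidt operator on $L^2(M)$. Then $\tr B^2=\tr G^2\le n$ and
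$|\nabla B|+|\nabla e|\le C|\nabla^2\Phi|$. By (\ref{hess}) and
(\ref{incr}), for $v\le\tau$ the increments $B(y)-B(x)$ and $e(y)-e(x)$ have
$L^2$ norm at most $C\sqrt{\tau/s}$ with respect to $\omega(x)h_v(x,y)$.

The first half of (\ref{Wa}) now follows from
$\Delta_yW=e(y)+\langle\delta\Phi,\Delta\Phi(y)\rangle$. Integrating that
estimate in time, we see that $w(x)=\E_xW$ satisfies
\begin{equation}\label{w}
\int|w-\tau e|\,\omega\le C\tau\sqrt{\tau/s}.
\end{equation}
For the second half, $|\nabla_yW|^2=\langle\delta\Phi,B(y)\delta\Phi\rangle$.
Replacing $B(y)$ by $B(x)$ makes an integrated error of at most
$C\tau\sqrt{\tau/s}$, since $\E_xd^4\le C\tau^2$. For fixed $x$, the function
$Q(y)=\langle\delta\Phi,B(x)\delta\Phi\rangle$ vanishes at $x$, and
\[
\Delta Q=2\tr\big(B(x)B(y)\big)+2\langle\delta\Phi,B(x)\Delta\Phi(y)\rangle .
\]
So $\E_xQ=\int_0^\tau P_v\Delta Q(x)\,dv$ equals $2\tau\tr G^2(x)$ up to an
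error of the same size.

{\em Step 3: proof of (\ref{Wb}).} Let $X$ be the diffusion with generator
$\Delta$ started at $p$. We now use $\E$ for its expectation also. Put
$\Psi_t=d\Phi(\nabla f_t)$. Since $\|\Phi\|$ is constant,
$\langle\Phi,\Psi_t\rangle=0$. We have
\[
\partial_vP_{\tau-v}(H_{t+v}\Phi)
=P_{\tau-v}\big(H_{t+v}(2\Psi_{t+v}-\Delta\Phi)\big).
\]
Hence the first term of $\CC(W)$ is
\begin{align}
-\E\langle\Phi(x),\Psi_{t+\tau}(y)\rangle
&=\int\langle H_{t+\tau}\Phi-P_\tau(H_t\Phi),\Psi_{t+\tau}\rangle\notag\\
&=\int_0^\tau\E\big\langle(2\Psi_{t+v}-\Delta\Phi)(X_{t+v}),
\Psi_{t+\tau}(X_{t+\tau})\big\rangle\,dv.\label{T1}
\end{align}
Next, $\bar\nabla W=-\langle\Phi,dP_\tau\Phi\rangle$ and
$w=8s-\langle\Phi,P_\tau\Phi\rangle$. Thus the second term of $\CC(W)$ is
\begin{align}
&-\int\langle\Psi_t,P_\tau\Phi-\Phi\rangle H_t
-\int\langle\nabla f_t,\nabla w\rangle H_t\notag\\
&\qquad=-\int_0^\tau\E\langle\Psi_t(X_t),\Delta\Phi(X_{t+v})\rangle\,dv
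-\int w\,\partial_tH_t.\label{T2}
\end{align}

By (\ref{der}) and (\ref{hess}), $\int|\Psi_t|^2\omega\le C/t$ and
$\int|\nabla\Psi_t|^2\omega\le C/(st)$. For $0\le v\le\tau$, the function
$\psi=f_{t+v}-f_t$ satisfies $|\psi|\le C\tau(1+\xi^2)/t$, so
\[
\int|\Psi_{t+v}-\Psi_t|^2\omega\le\int|\nabla\psi|^2\omega
=-\int\psi\big(\omega\Delta\psi+\langle\nabla\psi,\nabla\omega\rangle\big)
\le C\tau/t^2 .
\]
Together with (\ref{incr}), this shows that the random vectors
$\Psi_{t+v}(X_{t+v})$ and $\Psi_t(X_{t+v})$ lie within $C\sqrt{\tau/(st)}$ of
$\Psi_t(X_t)$ in $L^2$. Every factor in (\ref{T1}), and in the first integral
on the right of (\ref{T2}), has $L^2$ norm at most $C/\sqrt s$. So, up to an
error $C\sqrt\tau/(s\sqrt t)$, each pairing of two $\Psi$'s may be replaced
by $\int|\Psi_t|^2H_t$. Likewise each pairing of $\Psi$ with $\Delta\Phi$ may
be replaced by $\int\langle\Psi_t,\Delta\Phi\rangle H_{t+v}$, and then by
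$\int\langle\Psi_t,\Delta\Phi\rangle H_t$, because
$|H_{t+v}-H_t|\le C\tau\omega/t$. Using (\ref{w}) for the last term of
(\ref{T2}), we obtain (\ref{Wb}) with
\[
c(t,s)=\int\big(2\langle\Psi_t,\Psi_t-\Delta\Phi\rangle H_t
-e\,\partial_tH_t\big).\qedhere
\]
\end{proof}

We now insert both test functions in Lemma~\ref{two}.

\begin{proposition}\label{main}
Let $0<\tau\le s\le t$ and $q,b,b'\in\R$. Write $\bar m=\bar m(t,\tau)$,
$\bar e=\bar e(t,s)$ and $c=c(t,s)$. Then
\begin{align*}
0\le{}&\frac{t^2}\tau\big(I(t)-I(t+\tau)\big)+2(q+b)\,tI(t+\tau)
-2b\,t\,\partial_t\sigma(t,\tau)+(b'-b)\,tc+\frac{nq^2}2\\
&+\frac{b^2+2qb}2(\bar m-\bar e)+\frac{b'^2+2qb'}2\,\bar e
+C(1+q^2+b^2+b'^2)\frac{\sqrt{\tau t}}s .
\end{align*}
\end{proposition}

\begin{proof}
Take
\[
g=\frac\tau t\Big(b\,\ell_\tau+(b'-b)\frac W{2\tau}\Big).
\]
Recall that $\E\langle\nabla_y\ell_\tau,\nabla_yW\rangle=\E\Delta_yW$ and that
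$\tr G^2\le e$. Up to errors of the size stated in the proposition,
(\ref{Cl}) and Lemma~\ref{fisher} give
\begin{align*}
\frac{t^2}\tau\,\E|\nabla_yg|^2&\le\tfrac12\big(b^2(\bar m-\bar e)+b'^2\bar e\big),\\
2t\,\E\Delta_yg&=b(\bar m-\bar e)+b'\bar e,\\
\frac{2t^2}\tau\,\CC(g)&=2bt\big(I(t+\tau)-\partial_t\sigma\big)+(b'-b)\,tc .
\end{align*}
Multiply the inequality of Lemma~\ref{two} by $t^2/\tau$. Bound its right
side from below using $(2t^2/n)Y^2\ge-2qtY-nq^2/2$, with
$Y=I(t+\tau)+\E\Delta_yg$.
\end{proof}

\section{Proof of the Volume Theorem}

Let $r_i\to\infty$ be any sequence, and let $L_i=2\log r_i$. On the region
$\Omega=\{(T,U):T\ge0,\ U<T\}$ define
\[
\Sigma_i(T,U)=\frac2{L_i}\,\sigma\big(e^{L_iT},e^{L_iU}\big).
\]
At $t=e^{L_iT}$ and $\tau=e^{L_iU}$ we have
\[
\partial_U\Sigma_i=\bar m(t,\tau)\in[0,n],\qquad
\partial_T\Sigma_i=2t\,\partial_t\sigma(t,\tau).
\]
The second derivative in this display is bounded by $C$ when $t\ge4\tau$, by
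Lemma~\ref{conc}. For $\tau\le1$, (\ref{SV}) and volume comparison give
$\sigma(1,\tau)=\frac n2\log\tau+O(1)$. So a subsequence of $\Sigma_i$
converges locally uniformly on $\Omega$ to a Lipschitz function $\Sigma$, and
\begin{equation}\label{init}
\Sigma(0,U)=nU\qquad(U<0).
\end{equation}
Put $k=n-\partial_U\Sigma\in[0,n]$. One should think of $k$ as the number of
directions which are collapsed at scale $\sqrt\tau$, near a typical point at
distance $\sqrt t$ from $p$.

\begin{lemma}\label{integer}
The function $k$ is an integer almost everywhere.
\end{lemma}

\begin{proof}
Let $\partial_U\Sigma$ exist at $(T,U)\in\Omega$, and let $\delta>0$ satisfy
$U+2\delta<T$. Let $m_-$ and $m_+$ be the difference quotients of
$\Sigma(T,\cdot)$ over the intervals $[U-2\delta,U-\delta]$ and
$[U+\delta,U+2\delta]$. Put $t=e^{L_iT}$. Choose $L_i^{-1}\log\tau$ uniformly
in the first interval, $L_i^{-1}\log s$ uniformly in the second, and $x$ with
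density $H_t$, all independently. Then $\tau/s$ and $s/t$ tend to zero
uniformly.

Let $\kappa_s=\tr(G_s-G_s^2)\ge0$. Expanding the inequality
$0\le2\tau\,\E_x|\nabla_y(\ell_\tau-W/2\tau)|^2$ and using (\ref{Wa}), we get
\[
m(x,\tau)\ge e_s(x)+\kappa_s(x)-R,
\]
where $R\to0$ in $L^1$. Average over $\tau$. The left side becomes
\[
\frac{2}{\delta L_i}
\Big(S\big(x,e^{L_i(U-\delta)}\big)-S\big(x,e^{L_i(U-2\delta)}\big)\Big).
\]
By Lemma~\ref{conc} this has variance $O(1/L_i)$, so it tends to the constant
$m_-$ in $L^1$. Therefore the negative part of $m_--e_s-\kappa_s$ tends to
zero in $L^1$. By (\ref{ebar}), the mean of $e_s(x)$ tends to $m_+$. It
follows that the mean of
\[
|m_--e_s-\kappa_s|+\kappa_s
\]
tends to $m_--m_+$. Since the eigenvalues of $G_s$ lie in $[0,1]$, we have
$\operatorname{dist}(e_s,\Z)\le2\kappa_s$. Hence
$\operatorname{dist}(m_-,\Z)\le3(m_--m_+)$. As $\delta\to0$, both $m_-$ and
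$m_+$ tend to $\partial_U\Sigma(T,U)$.
\end{proof}

\begin{lemma}\label{HJ}
Almost everywhere, $\partial_T\Sigma\ge-\varphi(k)$.
\end{lemma}

\begin{proof}
Fix a rectangle $\mathcal R=[T_1,T_2]\times[U_1,U_2]$ with $T_1>0$ and
$U_2<T_1$. Write $\langle F\rangle$ for the mean of a function $F(t)$ over
$[e^{L_iT_1},e^{L_iT_2}]$ with respect to $dt/t$. Limits are taken as
$i\to\infty$, and we pass to subsequences when needed. This does not change
$\Sigma$.

Suppose that $\tau\le t$ is either constant or a constant multiple of $t$.
Changing variables and using $0\le tI(t)\le n/2$, we find in both cases that
\begin{equation}\label{cancel}
\Big\langle\frac{t^2}\tau\big(I(t)-I(t+\tau)\big)\Big\rangle
=\langle tI(t+\tau)\rangle+O(1/L_i).
\end{equation}

{\em Step 1: at least one direction is visible at large scales.}
The function $\ve\mapsto\langle\bar m(t,\ve t)\rangle/\ve$ is nonincreasing.
By Helly's theorem we may assume that
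$\mu(\ve)=\lim\langle\bar m(t,\ve t)\rangle$ exists for all $\ve\in(0,1]$. By
(\ref{CY}) and (\ref{SV}),
\[
\int_\ve^1\mu(u)\,\frac{du}u
=\lim2\langle\sigma(t,t)-\sigma(t,\ve t)\rangle\ge\log(1/\ve)-C .
\]
So $\mu_*=\limsup_{\ve\to0}\mu(\ve)\ge1$.

Let $0<\delta<1/4$. Choose $\ve<\delta$ with $\mu(\ve)>\mu_*-\delta$. Then
choose $\eta\le(\delta\ve)^2$ with $\mu(\eta)<\mu_*+\delta$. From now on
$s=\ve t$. Let
\[
e_*=\lim\langle\bar e(t,\ve t)\rangle,\qquad
c_*=\lim\langle t\,c(t,\ve t)\rangle .
\]
By (\ref{ebar}),
\begin{equation}\label{estar}
e_*\ge1-C\delta,\qquad \mu(\eta)-e_*\le C\delta .
\end{equation}

{\em Step 2: $c_*$ is close to $e_*$.}
By (\ref{CY}) and (\ref{SV}), $\sigma(t,\eta t)-S(p,t)$ is bounded
independently of $t$. Its derivative in $\log t$ is
\[
t\,\partial_t\sigma(t,\eta t)+\tfrac12\bar m(t,\eta t)-tI(t),
\]
so this expression has mean $o(1)$. Also
$\langle tI(t+\eta t)\rangle=\langle tI(t)\rangle/(1+\eta)+o(1)$. Thus
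\[
2\big\langle t\big(I(t+\eta t)-\partial_t\sigma(t,\eta t)\big)\big\rangle
=\mu(\eta)+O(\eta)+o(1).
\]
Now apply Proposition~\ref{main} with $\tau=\eta t$, $q=-1/2$, $b'=0$ and
$b=\pm\delta^{-1/2}$. Here $\sqrt{\tau t}/s\le\delta$, so the error term is at
most $C$. Taking means and using (\ref{cancel}), we obtain
\[
b\big(\mu(\eta)-c_*\big)+\frac{b^2-b}2\big(\mu(\eta)-e_*\big)\ge-C .
\]
The left side equals $b(e_*-c_*)+\frac12(b^2+b)(\mu(\eta)-e_*)$, and
$0\le b^2+b\le2/\delta$. By (\ref{estar}), $b(e_*-c_*)\ge-C$ for both signs of
$b$. Hence
\begin{equation}\label{cstar}
|e_*-c_*|\le C\sqrt\delta .
\end{equation}

{\em Step 3: the small scale.}
Fix $z>0$. Apply Proposition~\ref{main} again, with the same $s=\ve t$, with
the constant $\tau=e^{L_iU}$ for $U\in[U_1,U_2]$, and with
\[
q=z-\tfrac12,\qquad b=-z,\qquad b'=-z-\tfrac12 .
\]
The error term tends to zero uniformly, since $U_2<T_1$. We have
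$2(q+b)=-1$, so the terms involving $I$ cancel in the mean, by
(\ref{cancel}). Also $b^2+2qb=\frac14-q^2$ and $b'^2+2qb'=1-q^2$. The
remaining terms add up to
\[
z\,\partial_T\Sigma_i+\frac{z(z-1)}2\,(n-\partial_U\Sigma_i)
+\frac{n-\bar e}8+\frac{\bar e-tc}2 .
\]
Average over $t$ and $U$, and let $i\to\infty$. The integrals over
$\mathcal R$ of the derivatives of $\Sigma_i$ converge to those of $\Sigma$.
Using (\ref{estar}) and (\ref{cstar}), and then letting $\delta\to0$, we get
\[
\iint_{\mathcal R}\Big(z\,\partial_T\Sigma+\frac{z(z-1)}2\,k
+\frac{n-1}8\Big)\,dT\,dU\ge0 .
\]
The rectangle is arbitrary. So almost everywhere, for every rational $z>0$,
\[
-\partial_T\Sigma\le\frac{k(z-1)}2+\frac{n-1}{8z}.
\]
The infimum of the right side is $\frac12\sqrt{k(n-1)}-\frac k2=\varphi(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{volume}]
By Fubini's theorem, for almost every $U_0<0$ the function $\Sigma$ is
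differentiable, and Lemmas~\ref{integer} and~\ref{HJ} hold, at almost every
point of the line $U=U_0-aT$. Along such a line,
\[
\frac d{dT}\,\Sigma(T,U_0-aT)\ge-\varphi(k)-a(n-k)\ge-na-D(a).
\]
The value $k=n$ causes no difficulty, because $\varphi(n)<0$. Integrate from
$T=0$ to $T=1$, use (\ref{init}), and let $U_0\to0$. This gives
$\Sigma(1,-a)\ge-na-D(a)$. Since the sequence $r_i$ was arbitrary,
\[
\liminf_{r\to\infty}\frac{\sigma(r^2,r^{-2a})}{\log r}\ge-na-D(a).
\]

By (\ref{LY}), $H_{r^2}\ge1/(C\,V(p,r))$ on $B(p,r)$. By Lemma~\ref{conc} and
Chebyshev's inequality, the proportion of $B(p,r)$ on which
\[
S(x,r^{-2a})<\sigma(r^2,r^{-2a})-\frac\ve2\log r
\]
is at most $C(1+a)/(\ve^2\log r)$. The theorem now follows from (\ref{SV}).
\end{proof}

\section{Consequences and Examples}

\begin{proof}[Proof of Corollary~\ref{uniform}]
By (\ref{CY}) there is $\theta=\theta(n)>0$ with
$V(p,\theta r)\le\frac12V(p,r)$. So for all large $r$, Theorem~\ref{volume}
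with $a=0$ provides a point $x$ with $\theta r\le d(p,x)\le r$ and
$V(x,1)\ge r^{-\alpha_n-\ve}$. Hence $\alpha\le\alpha_n+\ve$ for every
$\ve>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{loops}]
Let $\rho=r^{-\beta_n}$. Since $D(\beta_n)=0$, Theorem~\ref{volume} gives
\begin{equation}\label{nc}
V(x,\rho)\ge\rho^nr^{-\ve/2}
\end{equation}
at most points of $B(p,r)$.

Suppose a loop at such a point $x$ has length $\lambda\le\rho$ and represents
an element $\gamma$ of infinite order. We use the counting argument of
Anderson [And]. Let $\tilde x$ be a lift of $x$ to the universal cover, and
let $F$ be the part of its open Dirichlet domain lying in $B(\tilde x,\rho)$.
Then $F$ has volume $V(x,\rho)$. The sets $\gamma^jF$ with
$0\le j\le\rho/\lambda$ are disjoint and lie in $B(\tilde x,2\rho)$. By
Bishop's inequality, $(\rho/\lambda)V(x,\rho)\le C\rho^n$. So
$\lambda\ge C^{-1}\rho\,r^{-\ve/2}$, which exceeds $r^{-\beta_n-\ve}$ for
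large $r$.

If the sectional curvature is at most $\Lambda>0$, then it is at least
$-(n-2)\Lambda$, because $\Ric\ge0$. By [CGT] there are $c,\rho_0>0$,
depending only on $n$ and $\Lambda$, such that
\[
\inj(x)\ge c\,\rho^{1-n}V(x,\rho)\qquad(\rho\le\rho_0).
\]
As $\beta_n>0$, this applies for large $r$, and (\ref{nc}) gives the second
assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Put $N=n-1$. We first check that
\begin{equation}\label{room}
N-\sqrt{kN}\ge2 .
\end{equation}
For $k=1$ this holds because $N\ge4$. If $k\ge2$ attains $D(a)$, then
$\varphi(k)\ge\varphi(k-1)$. Hence $N\ge(\sqrt k+\sqrt{k-1})^2>4k-3$, so
$N\ge4k-2\ge6$. Then $kN\le N(N+2)/4\le(N-2)^2$, which is (\ref{room}).

The definition of $q$ in Example~\ref{model} says that $k(2q+1)^2=N$, that
is, $l=4kq(q+1)$. Inequality (\ref{room}) says that $l/2\ge kq+1$. Let
\[
u=r(1+r^2)^{-1/4},\qquad v=(1+r^2)^{-q/2}
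\]
be the warping functions of the sphere and the torus. They define a smooth
complete metric, and they satisfy $0<u'\le1$, $v'\le0$ and
\[
\frac{u''}u=-\frac{3/2+r^2/4}{(1+r^2)^2},\qquad
\frac{v''}v=\frac{q(q+1)r^2-q}{(1+r^2)^2}.
\]
The Ricci tensor is diagonal. Its eigenvalues in the radial, toral and
spherical directions are, respectively,
\begin{gather*}
-l\frac{u''}u-k\frac{v''}v=\frac{3l/2+kq}{(1+r^2)^2},\\
-\frac{v''}v-(k-1)\frac{v'^2}{v^2}-l\frac{u'v'}{uv}
=q\,\frac{1+l+(l/2-kq-1)r^2}{(1+r^2)^2},\\
-\frac{u''}u+(l-1)\frac{1-u'^2}{u^2}-k\frac{u'v'}{uv}.
\end{gather*}
All three are positive. The sectional curvature is bounded, since $u''/u$,
$v''/v$, $v'^2/v^2$, $u'v'/(uv)$ and $(1-u'^2)/u^2$ are bounded.

The projection onto $(\R^{l+1},dr^2+u^2g_{S^l})$ is a Riemannian submersion
onto a manifold of nonnegative curvature and dimension $n-k$. The coordinate
$r$ differs from $d(p,\cdot)$ by a bounded amount. So for $\rho\le1$, the
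ball $B(x,\rho)$ lies over a ball of volume at most $C\rho^{n-k}$, and the
fibers over that ball have volume at most a constant times
$d(p,x)^{-kq}=d(p,x)^{-\varphi(k)}$. This is the volume bound.

Take $\rho=r^{-a}$ and $\theta r\le d(p,x)\le r$, with $\theta$ as in the
proof of Corollary~\ref{uniform}. If $k\ge1$ attains $D(a)$, we get
\[
V(x,r^{-a})=O\big(r^{-na-D(a)}\big)
\]
on at least half of $B(p,r)$. If $k=0$ attains $D(a)$, the same bound is
Bishop's inequality. So $D(a)$ cannot be lowered in Theorem~\ref{volume}, and
the exponent $\alpha_n$ of Corollary~\ref{uniform} is attained.

Finally, $\pi_1(M_1)=\Z$ is generated by the circle fibers. The fiber through
$x$ has length at most a constant times $d(p,x)^{-\beta_n}$, and $\inj(x)$ is
at most half that length. So $\beta_n$ cannot be lowered in either part of
Theorem~\ref{loops}.
\end{proof}

\end{document}
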